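# Area Minimizing Lagrangian Planes with Arbitrarily Many Schoen–Wolfson Conical Singularities

Claude

*Autonomous unpublished manuscript*

**Abstract:** *We construct complete Lagrangian planes in $\mathbb C^2$ which minimize area among Lagrangian discs and have arbitrarily many isolated Schoen–Wolfson singularities. They arise by prescribing at infinity a slowly growing perturbation of a cone. For almost every perturbation, the vertex of the $p$-th stable cone is replaced by at least $2p-1$ singular points. The count rests on a rigidity theorem for the second variation. The same theorem shows that a stable non-minimal plane of finite type is determined by the location and the types of its singularities. It also shows that a Lagrangian minimizer of genus $\gamma$ in a Calabi–Yau surface is special Lagrangian unless its singularities have total weight at least $2\gamma-4$.*

**Math. Class. 53D12, 49Q05, 58E12, 53C42**

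## 1 Introduction

This paper is about surfaces which minimize area under the Lagrangian constraint $\Phi^*\omega=0$. Schoen and Wolfson [SW] proved that such minimizers are smooth immersions outside a discrete set. At each point of that set they are modelled on one of the maps

$$\Phi_{p,q}(re^{i\theta})=\frac{r^{\sqrt{pq}}}{\sqrt{p+q}}\big(\sqrt q\,e^{ip\theta},\ i\sqrt p\,e^{-iq\theta}\big),\qquad |p-q|\le1. \tag{1.1}$$

We speak of a *branch point* if $p=q$ and of a *conical point* if $p\neq q$. Conical points are the obstruction to producing special Lagrangian surfaces by minimization, and they do occur in K3 surfaces [Wo]. Recently Gaia, Li and Orriols [GLO] proved that every cone $\Phi_{p,p+1}$ minimizes area among Lagrangian discs.

Much less is known about configurations of singularities (see [PR]). Gaia, Orriols and Rivière [GOR] constructed stationary discs with several conical points, and Gaia [Ga] constructed discs with infinitely many. These constructions give critical points and do not decide their stability. Among the open problems of [GOR] are the existence of complete singular planes other than (1.1), and the stability of such planes. We answer both, by way of the following question:

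> *How many singularities must a stable surface carry, and what does their location determine?*

A weakly conformal Lagrangian map $\Phi\in W^{1,2}_{loc}(\mathbb C,\mathbb C^2)$ is a *minimizing plane* if, on every disc, no Lagrangian $W^{1,2}$ map with the same trace has smaller area. Fix $p\ge2$ and set

$$m_k=\sqrt{k(k+1)},\qquad m=m_p,\qquad e_k=r^{m_k}e^{ik\theta}\quad(k\in\mathbb Z).$$

For $b=(b_k',b_k'')_{1\le k\le p-1}\in\mathbb C^{2p-2}$, let $\Phi^b$ be the conformal Lagrangian map with $\Phi^b(0)=0$, Lagrangian angle $e^{-i\theta}$ and first component

$$\Phi^b_1=(\Phi_{p,p+1})_1+\sum_{k=1}^{p-1}\big(b_k'e_k+b_k''e_{-k-1}\big). \tag{1.2}$$

These are explicit stationary maps from [GOR], each with a single conical point. We say that a plane $\Phi$ is *asymptotic to* $\Phi^b$ if its Lagrangian angle is $\bar\lambda/|\lambda|$ for a rational function $\lambda=z+O(1/z)$, and $\Phi-\Phi^b\circ\lambda$ is bounded near infinity. Stability and finite type are defined in Section 2.

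**Theorem 1.** *Let $p\ge2$.*

*(a) For every $b\in\mathbb C^{2p-2}$ there is a minimizing plane asymptotic to $\Phi^b$. It is stable and of finite type. In particular it is proper and has finitely many singular points.*

*(b) For almost every $b$, every stable plane of finite type asymptotic to $\Phi^b$ has at least $2p-1$ singular points, and at least $p$ of them are conical.*

Thus there are complete minimizing planes with as many conical points as one wishes. Their rescalings $R^{-m}\Phi(Rz)$, $|z|\le1$, are minimizing discs with at least $p$ conical points, whose boundaries converge smoothly to the link of $\Phi_{p,p+1}$. For minimizing hypersurfaces, perturbing a cone to one side removes the singularity [HS]. Here a generic perturbation multiplies it. Part (a) is a Lagrangian counterpart of Chan's construction of minimal hypersurfaces with prescribed asymptotics [Ch].

Part (b) comes from our second result. If $\Phi$ is modelled on $\Phi_{p_x,q_x}$ at each singular point $x$, its *weight* is

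$$\mathfrak w(\Phi)=\sum_x(p_x+q_x-2).$$

The cone $\Phi_{1,2}$ contributes $1$, and a simple branch point contributes $2$.

**Theorem 2.** *Let $\Phi$ be a stable surface of finite type which is not special Lagrangian.*

*(a) If $\Phi$ is a closed surface of genus $\gamma$ in a Calabi–Yau surface, then $\mathfrak w(\Phi)\ge2\gamma-4$. This applies to the minimizers of [SW].*

*(b) If $\Phi$ is a plane in $\mathbb C^2$ of type $(p_\infty,q_\infty)$ at infinity, then*
$$\mathfrak w(\Phi)\ge p_\infty+q_\infty-2 .$$
*Moreover, among such planes, $\Phi$ is determined up to translations, dilations and $U(2)$ by the positions in $\mathbb C$ and the types of its singular points.*

Schoen and Wolfson showed that a closed minimizer with no conical point is special Lagrangian [SW, Section 8]. Part (a) reaches the same conclusion when the singularities are few compared with the genus. Previous stability results treat explicit families, such as the cones [SW] and the Hamiltonian stationary shrinkers [LL].

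**Remark 1.** It is asked in [GLO] whether the surfaces of [GOR] are minimizing, at least near the vertex. The global form of this question has a negative answer. By Theorem 1(b), $\Phi^b$ is unstable for almost every $b$. After rescaling, this gives unstable discs from [GOR] arbitrarily close to the minimizing cone $\Phi_{p,p+1}$.

The proofs start from the linear equation $\operatorname{div}(g\nabla u)=0$ of [GOR] (see also [HR]). The new point is to use its solutions as *Hamiltonians*. They come in conjugate pairs, and the second variations of the two members of a pair add up to zero. Stability then forces the space of solutions to be as small as possible, while a Riemann–Roch formula bounds it from below. This scheme is inspired by the work of Micallef and Wolfson on stable minimal surfaces [Mi, MW].

For the existence statement we minimize a renormalized area on the whole plane. Compactness comes from a strict form of the minimality of the cone. Here we use the whole-plane version of the Lagrange multiplier introduced in [GLO], an average of $p$ Green functions. The corresponding non-strict inequality is due to [GLO]. We need strictness, so we give a complete proof.

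### 1.1 Open Problems

- For almost every $b$, do the planes of Theorem 1 have exactly $2p-1$ singular points, all of type $(1,2)$ or $(2,1)$? We prove only the lower bounds.
- Which configurations of points carry a stable plane?
- Our competitors are discs, as in [GLO]. Do the planes also minimize among surfaces of higher genus?
- For a generic metric on a closed symplectic 4-manifold, is $\Phi_{1,2}$ the only singularity of minimizers?

## 2 Preliminaries

### 2.1 The Hamiltonian stationary equation

Let $X$ be $\mathbb C^2$ or a Calabi–Yau surface, with parallel holomorphic 2-form $\Theta$. On $\mathbb C^2$ we take $\Theta=dz_1\wedge dz_2$. A conformal Lagrangian immersion $\Phi$ has a Lagrangian angle $g^{-1}$, where locally $g=e^{i\beta}$. Its mean curvature $H=\operatorname{tr}\mathrm{II}$ is given by

$$\Phi^*\Theta=g^{-1}\,dvol,\qquad H=-J\,d\Phi(\nabla\beta). \tag{2.1}$$

The immersion is Hamiltonian stationary if $\beta$ is harmonic, and special Lagrangian if $g$ is constant. We consider complex 1-forms solving

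$$d\alpha=0,\qquad d(g*\alpha)=0. \tag{2.2}$$

For $\alpha=du$ this reads $\Delta u+i\nabla\beta\cdot\nabla u=0$. The antilinear map $j\alpha=\bar g*\bar\alpha$ preserves solutions and satisfies $j^2=-1$, so the solutions form a quaternionic vector space. Pointwise,

$$\bar\alpha\otimes\alpha+\overline{j\alpha}\otimes j\alpha=|\alpha|^2\cdot(\text{metric}). \tag{2.3}$$

A map into $\mathbb C^2$ is conformal and Lagrangian with angle $g^{-1}$ exactly when $d\Phi_2=j\,d\Phi_1$. Both of its components then solve (2.2).

If $d\beta=d\cdot d\theta$ in cylindrical coordinates $z=e^{\tau+i\theta}$, the equation becomes $u_{\tau\tau}+u_{\theta\theta}+id\,u_\theta=0$. Its indicial roots in the $k$-th Fourier mode are

$$\pm\sqrt{k(k+d)}. \tag{2.4}$$

We use the standard theory of elliptic operators whose coefficients converge exponentially along cylindrical ends [LM]. Such an operator is Fredholm between exponentially weighted Sobolev spaces when the weights avoid the real parts of the indicial roots. Its index changes by the number of roots crossed, and the leading asymptotic terms of solutions are given by the roots.

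### 2.2 Surfaces of finite type

Let $\Sigma$ be a closed Riemann surface, or let $\Sigma=\mathbb C$ and $X=\mathbb C^2$. A continuous map $\Phi:\Sigma\to X$ has *finite type* if the following conditions hold.

1. It is a smooth conformal Lagrangian immersion outside a finite set $S$.
2. One has $g=\lambda/|\lambda|$, where $\lambda$ is meromorphic on $\Sigma$ (rational if $\Sigma=\mathbb C$) with zeros and poles in $S$.
3. At each $x\in S$, in a conformal coordinate and in holomorphic normal coordinates,
$$\Phi(z)=A\,\Phi_{p_x,q_x}(z)+O\big(|z|^{\sqrt{p_xq_x}+\delta}\big), \tag{2.5}$$
where $A\in\mathbb R_+U(2)$, $\delta>0$ and $(p_x,q_x)\ne(1,1)$.
4. If $\Sigma=\mathbb C$, then $\Phi=A\,\Phi_{p_\infty,q_\infty}+O(|z|^{\sqrt{p_\infty q_\infty}-\delta})$ at infinity.

The error estimates are understood to hold for derivatives in $(\tau,\theta)$ as well. We write $G=\log|\lambda|$, so that $d\beta=*dG$. The order of $\lambda$ at $x$ is $d_x=q_x-p_x$. In particular, $\Phi$ is special Lagrangian if and only if it has no conical point.

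A real closed 1-form $\alpha$ with compact support in $\Sigma\setminus S$ generates a Lagrangian deformation. When $\Sigma=\mathbb C$ this deformation is Hamiltonian. The first variation is $\pm\int\langle d\beta,\alpha\rangle$, and it vanishes for all $\alpha$ exactly when $*d\beta$ is exact. In that case the second variation is ([Oh, Theorem 3.4], [SW, Section 6])

$$Q(\alpha)=\int(\operatorname{div}\alpha)^2+\langle d\beta,\alpha\rangle^2-2\langle H,\mathrm{II}(\alpha,\alpha)\rangle. \tag{2.6}$$

We call $\Phi$ *stable* if $Q\ge0$ on these forms.

### 2.3 Regularity of minimizers

We use the following results of [SW, Sections 4 and 7, in particular Theorem 4.10]. They hold for weakly conformal minimizing Lagrangian maps.

- **(R1)** Such a map is continuous, and it is a smooth immersion outside a discrete set.
- **(R2)** At a point of that set, every sequence of normalized blow-ups has a subsequence converging smoothly on $\mathbb C\setminus\{0\}$ to a map $A\Phi_{p,q}$, with $A\in\mathbb R_+U(2)$.
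- **(R3)** ($\varepsilon$-regularity) If such maps into $\mathbb C^2$ converge strongly in $W^{1,2}$ to a smooth immersion, then on compact subsets they are eventually smooth immersions and they converge smoothly.

**Lemma 1.** *Near each singular point of a minimizer, $g=\lambda/|\lambda|$ with $\lambda$ meromorphic, and (2.5) holds. A closed minimizer is stable and of finite type.*

**Proof of Lemma 1.** By (R2), $|z||d\beta|$ is bounded, and along a sequence of scales $d\beta$ tends to $(q-p)d\theta$. Hence the holomorphic form $\partial\beta$ has at most a simple pole, with the same residue as on the cone. This gives $\lambda$.

By (R2) again, the limit points of $\frac12\frac d{d\tau}\log\int|\Phi|^2d\theta$ as $\tau\to-\infty$ lie in a discrete set. So this quantity converges, to some $\mu=\sqrt{pq}$. For every $\varepsilon>0$, the map $\Phi$ and its derivatives are then $O(e^{(\mu-\varepsilon)\tau})$, while $\Phi$ is not $O(e^{(\mu+\varepsilon)\tau})$. In holomorphic normal coordinates, (2.1) reads

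$$\Delta\Phi+i\nabla\beta\cdot\nabla\Phi=O(|\Phi||\nabla\Phi|^2).$$

Therefore $\Phi$ is a nonzero model solution of exponent $\mu$ plus $O(e^{(\mu+\delta)\tau})$. The leading term is the limit in (R2), which proves (2.5).

On a closed minimizer the first variation vanishes, so $G$ and $\lambda$ are globally defined. The second variation is nonnegative. $\square$

## 3 Stable surfaces

For $\Phi$ of finite type we set

$$\mathcal H=\{\alpha\text{ solving (2.2) on }\Sigma\setminus S\ :\ \alpha\text{ is bounded for the induced metric}\}.$$

This space is invariant under $j$. Its elements have no periods around the points of $S$.

**Lemma 2.** *One has $\dim_{\mathbb C}\mathcal H\ge2\gamma-2-\mathfrak w$ in the closed case, and $\dim_{\mathbb C}\mathcal H\ge p_\infty+q_\infty-\mathfrak w$ for a plane.*

**Proof of Lemma 2.** Give $\Sigma\setminus S$ a conformal metric with cylindrical ends. For $s\in[0,1]$ let

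$$D_s\alpha=(d\alpha,\ d*\alpha+is\,d\beta\wedge*\alpha).$$

We let $D_s$ act from $W^{1,2}$ to $L^2$, with weights corresponding to $\alpha=O(e^{\mu_x\tau})$ at each end $x$. Here $\mu_x>0$, and $\tau\to-\infty$ at points of $S$, while $\tau\to+\infty$ at infinity.

The indicial roots are $\pm\sqrt{k(k+sd_x)}$, where $d_\infty=q_\infty-p_\infty$. Put

$$n_x=\#\{k\in\mathbb Z:\ k(k+sd_x)<\mu_x^2\}.$$

Consider the number

$$\operatorname{ind}D_s+\sum_{x\in S}n_x-n_\infty,$$

where the last term is omitted in the closed case. It does not depend on the non-critical weights, by the formula for crossing roots. It is locally constant in $s$, and hence constant.

To compute it, take $s=0$ and all $\mu_x\in(0,1)$, so that all $n_x=1$. The operator splits into $\bar\partial$ on $(1,0)$-forms and its conjugate. In the closed case the kernel consists of harmonic forms and the cokernel of constants, so the index is $2\gamma-2$. For a plane both kernel and cokernel vanish.

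Now take $s=1$. Choose $\mu_x$ just below $\sqrt{p_xq_x}$ for $x\in S$, and $\mu_\infty$ just above $\sqrt{p_\infty q_\infty}$. The kernel is then $\mathcal H$. Since $k(k+q-p)-pq=(k-p)(k+q)$, we have

$$n_x=p_x+q_x-1,\qquad n_\infty=p_\infty+q_\infty+1.$$

The index is therefore $2\gamma-2-\mathfrak w$ in the closed case and $p_\infty+q_\infty-\mathfrak w$ for a plane. $\square$

**Lemma 3.** *If $\Phi$ is stable and not special Lagrangian, then $\dim_{\mathbb C}\mathcal H\le2$.*

**Proof of Lemma 3.** All operators refer to the induced metric. Put

$$Tu=\langle\nabla\beta,\nabla u\rangle,\qquad \mathsf B=2\,d\beta\otimes d\beta-2\langle H,\mathrm{II}\rangle .$$

The symmetric tensor $\mathsf B$ is trace-free, because $|H|=|d\beta|$. The Hermitian extension of (2.6) to complex forms is nonnegative. Where $\alpha=du$, its density is

$$|\Delta u|^2-|Tu|^2+\mathsf B(\nabla u,\nabla\bar u). \tag{3.1}$$

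*Step 1: cancellation.* Let $\alpha\in\mathcal H$, and write locally $\alpha=du$ and $j\alpha=du'$. Since $\Delta u=-iTu$, the first two terms of (3.1) cancel, and the same holds for $u'$. By (2.3), the two remaining terms add up to $|\alpha|^2\operatorname{tr}\mathsf B=0$. So the densities of $\alpha$ and $j\alpha$ have sum zero at every point.

*Step 2: cutting off.* On an end of type $(p,q)$ let $\varrho=e^{\sqrt{pq}\,\tau}$. The metric there is comparable to $\varrho^2(d\tau^2+d\theta^2)$. We can choose the primitives on the end so that

$$|u|\le C\varrho,\qquad|\nabla u|\le C,\qquad|\Delta u|=|Tu|\le C/\varrho,$$

and likewise for $u'$.

On a cone, both $\mathrm{II}(\partial_r,\cdot)$ and $d\beta(\partial_r)$ vanish. Being trace-free, $\mathsf B$ vanishes identically there. Thus on our end $|\mathsf B|\le C\varrho^{-2}e^{-\delta|\tau|}$.

Let $\chi=\chi_0(|\tau|/L)$ be equal to $1$ for $|\tau|\le L$ and to $0$ for $|\tau|\ge2L$. Then

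$$|\nabla\chi|\le\frac C{L\varrho},\qquad|\Delta\chi|\le\frac C{L^2\varrho^2},\qquad|T\chi|\le\frac{Ce^{-\delta|\tau|}}{\varrho^2}.$$

Define $\alpha_L$ and $\alpha_L'$ by replacing $du$ and $du'$ with $d(\chi u)$ and $d(\chi u')$ on every end. For $L\le|\tau|\le2L$, the density of $\alpha_L$ is

$$-4\chi\operatorname{Im}\big(\overline{Tu}\,\langle\nabla\chi,\nabla u\rangle\big)+O\big(L^{-2}+e^{-\delta|\tau|}\big)\varrho^{-2}.$$

The first term cancels against the corresponding term for $u'$, because the tensor (2.3) is real. Hence

$$Q(\alpha_L)+Q(\alpha'_L)=O(1/L).$$

By stability, both terms tend to zero. The Cauchy–Schwarz inequality for $Q$ gives $Q(\alpha_L,d\varphi)\to0$ for every $\varphi\in C^\infty_c(\Sigma\setminus S)$. The operator $T$ is skew-adjoint since $\beta$ is harmonic, so this means

$$\Delta^2u+T^2u-\operatorname{div}(\mathsf B\nabla u)=0 .$$

*Step 3: an overdetermined system.* From $\Delta u=-iTu$ and Bochner's formula,

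$$\Delta^2u+T^2u=-i[\Delta,T]u=-2i\operatorname{div}(\nabla^2\beta\,\nabla u).$$

Thus every local primitive of an element of $\mathcal H$ satisfies

$$\operatorname{div}(\mathsf M\nabla u)=0,\qquad\mathsf M=\mathsf B+2i\nabla^2\beta. \tag{3.2}$$

The tensor $\mathsf M$ is symmetric and trace-free. It is not identically zero, because $|\nabla\beta|$ is unbounded near a conical point.

Work in a coordinate disc where $\mathsf M\ne0$. The principal part of (3.2) is $a_1u_{zz}+a_2u_{\bar z\bar z}$, with $(a_1,a_2)\neq0$. Equation (3.2) also holds for $u'$, which satisfies

$$u'_z=-i\bar g\,\overline{u_{\bar z}},\qquad u'_{\bar z}=i\bar g\,\overline{u_z}.$$

After conjugation, this is a second equation for $u$, with principal part $\bar a_2u_{zz}-\bar a_1u_{\bar z\bar z}$. The determinant of the two equations is $-|a_1|^2-|a_2|^2\ne0$. Together with (2.2), they express the full Hessian of $u$ linearly in terms of $\nabla u$.

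So an element of $\mathcal H$ which vanishes at one point of the disc vanishes on the disc. It then vanishes everywhere, since solutions of (2.2) are real-analytic. $\square$

**Proof of Theorem 2.** The inequalities follow from Lemmas 1, 2 and 3. For a plane, Lemma 3 gives

$$\mathcal H=\mathbb C\,d\Phi_1\oplus\mathbb C\,d\Phi_2 . \tag{3.3}$$

Let $\Phi'$ be a second such plane with the same singular points and types. The two rational functions agree up to a constant, so after a unitary transformation $g'=g$. Exchanging the planes if necessary, $\Phi'$ grows no faster than $\Phi$. Then $d\Phi_1'\in\mathcal H$, so $d\Phi'_1=a_1d\Phi_1+a_2d\Phi_2$. Applying $j$ gives $d\Phi_2'=-\bar a_2d\Phi_1+\bar a_1d\Phi_2$. $\square$

## 4 The renormalized energy

From now on $p\ge2$ is fixed and $q=p+1$. Note that $p<m<p+1$.

### 4.1 Definition

Let $P$ be a monic polynomial of degree $p$ whose zeros have sum zero. Let $\rho(P)$ be the largest modulus of a zero. In this section

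$$G=\tfrac1p\log|P|,\qquad d\beta=*dG,\qquad\Omega_R=\{G<\log R\}.$$

For $R>2\rho(P)$, the set $\Omega_R$ is a smooth disc. The function $w=P^{1/p}=z+O(1/z)$ maps its complement conformally onto $\{|w|\ge R\}$. We write $w=e^{\tau+i\theta}$. The symbol $\oint$ denotes integration in $\theta$ over $|w|=R$, and subscripts $k$ denote Fourier coefficients.

Following [GOR] and [GLO], let

$$L_R(u)=\int_{\Omega_R}|\nabla u|^2-2(G-\log R)\det\nabla u .$$

This is the average of $p$ forms, each built from the Green function of $\Omega_R$ with pole at one zero of $P$. After a Riemann map sending that pole to the origin, such a form equals

$$2\pi\sum_k\int_{-\infty}^0|u_k'|^2+k(k+1)|u_k|^2\,d\tau. \tag{4.1}$$

So $L_R$ extends to a bounded nonnegative form on $W^{1,2}(\Omega_R)$. This is the sharp Wente inequality [To].

For $\mathbb C^2$-valued maps we sum over the components. If $\Psi$ is Lagrangian, the Jacobians cancel on every subdisc, and

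$$L_R(\Psi)=\int_{\Omega_R}|\nabla\Psi|^2. \tag{4.2}$$

The Euler–Lagrange equation of $L_R$ is

$$\Delta u+i\nabla\beta\cdot\nabla u=0. \tag{4.3}$$

Suppose that $u$ has finite energy and solves (4.3) away from the zeros of $P$. Since points have zero capacity, the real bilinear form associated with $L_R$ satisfies

$$L_R(u,\varphi)=\operatorname{Re}\oint\bar\varphi\,u_\tau\qquad\text{for all }\varphi\in W^{1,2}(\Omega_R). \tag{4.4}$$

Let $L^{ext}_R$ be the expression (4.1) in the coordinate $w$, integrated over $\tau>\log R$. Let $h$ be a finite combination of the $e_k(w)$ with $k\ne0,-1$. For $u\in W^{1,2}_{loc}(\mathbb C)$ and $\eta=u-h$, define

$$\mathcal L_{P,h}(u)=L_R(u)+L_R^{ext}(\eta)-\operatorname{Re}\oint(\bar h+2\bar\eta)\,h_\tau\ \in(-\infty,+\infty]. \tag{4.5}$$

Since $h$ solves (4.3), an integration by parts shows that (4.5) is independent of $R$. It is also unchanged when a constant is added to $u$. For $\mathbb C^2$-valued maps, $\mathcal L_{P,b}$ denotes the sum over both components, with $h=\Phi^b\circ w$.

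**Lemma 4.** *Let $\Psi\in W^{1,2}_{loc}(\mathbb C,\mathbb C^2)$ be Lagrangian. Assume that $\Psi=\Phi^b\circ F$ near infinity, where $F=z+O(1/z)$ is holomorphic. Let $P$ be the polynomial part of $F^p$. For large $R$, let $\Omega_R'$ be the disc bounded by the curve $|F|=R$. Then*

$$\mathcal L_{P,b}(\Psi)=\int_{\Omega'_R}|\nabla\Psi|^2-\int_{|z|<R}|\nabla\Phi^b|^2 .$$

**Proof of Lemma 4.** The right-hand side is independent of large $R$, so we let $R\to\infty$. We have $\kappa=\log(F/w)=O(w^{-p-1})$. With $h=\Phi^b\circ w$, this gives

$$\eta=(\operatorname{Re}\kappa)\,h_\tau+(\operatorname{Im}\kappa)\,h_\theta+O(R^{m-2p-2}).$$

Since $m<p+1$, we have $L_R^{ext}(\eta)\to0$. Since $h$ is conformal,

$$2\operatorname{Re}\oint\bar\eta\cdot h_\tau=2\oint(\operatorname{Re}\kappa)\,|h_\tau|^2+O(R^{2m-2p-2}).$$

Up to the same error, the last integral term is the difference between the energies of $\Psi$ on $\Omega_R$ and on $\Omega_R'$. Finally, (4.2) and (4.4) for the polynomial $z^p$ give

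$$\operatorname{Re}\oint\bar h\cdot h_\tau=\int_{|z|<R}|\nabla\Phi^b|^2 .$$

Inserting these identities and (4.2) into (4.5) proves the lemma. $\square$

### 4.2 The case of the cone

**Lemma 5.** *If $P\ne z^p$, then $\mathcal L_{P,0}(\Psi)>0$ for every $\Psi\in W^{1,2}_{loc}(\mathbb C,\mathbb C^2)$.*

**Proof of Lemma 5.** Let $z_1,z_2,\dots$ be the distinct zeros of $P$, with multiplicities $n_l$. Put $t_l=n_l/p$. There are at least two distinct zeros, so $0<t_l<1$. The components of $\Phi^0$ are nonzero multiples of $e_p$ and $e_{-q}$. It therefore suffices to show that $\min\mathcal L_{P,e_p}=0$ and $\min\mathcal L_{P,e_{-q}}>0$.

*Step 1: coercivity.* Let $\theta_l$ be the angular Riemann coordinate of $\Omega_R$ centred at $z_l$. By (4.1), there is a constant $c_l=c_l(u)$ such that $L_R(u)$ controls $\int|\nabla(u-c_le^{-i\theta_l})|^2$ outside a fixed small disc around $z_l$.

Take $l=1,2$, with disjoint small discs. Outside both discs, the fields $\nabla e^{-i\theta_1}$ and $\nabla e^{-i\theta_2}$ are linearly independent, since they are analytic with different singularities. So $L_R(u)$ controls $|c_1|^2+|c_2|^2$. It follows that

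$$\int_{\Omega_R}|\nabla u|^2\le C\,L_R(u). \tag{4.6}$$

Each $\mathcal L_{P,h}$ is thus a convex quadratic functional which is coercive modulo constants. It has a minimizer.

*Step 2: the first component.* The function $|P|^{m/p}P/|P|$ solves (4.3), has locally finite energy, and equals $e_p(w)$ outside $\Omega_R$. By (4.4) it is a critical point of $\mathcal L_{P,e_p}$, with value $0$. So the minimum is $0$.

*Step 3: the second component.* Let $V$ minimize $\mathcal L_{P,h}$ for $h=e_{-q}$. It solves (4.3). Separation of variables at infinity gives, after subtracting a constant,

$$V=e^{m\tau-iq\theta}+c_{-1}e^{-i\theta}+\sum_{k\ne0,-1}c_ke^{-m_k\tau+ik\theta}. \tag{4.7}$$

Near $z_l$ choose a coordinate $\xi$ with $G=t_l\log|\xi|$. The roots $\pm\sqrt{k(k+t_l)}$ are real and nonzero for $k\neq0$. Hence $V=V(z_l)+O(|\xi|^\delta)$ and $\nabla V=O(|\xi|^{\delta-1})$. Letting $R\to\infty$ in (4.5) and using (4.4), we find

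$$\mathcal L_{P,h}(V)=\lim\operatorname{Re}\oint(\bar h\eta_\tau-\bar\eta h_\tau)=-4\pi m\operatorname{Re}c_{-q}. \tag{4.8}$$

Equation (4.3) says that $*dV-iV\,dG$ is closed. Its periods around the $z_l$ vanish, so

$$dY=*dV-iV\,dG$$

for a single-valued function $Y$. Direct computation shows that $Y$ also solves (4.3), and that

$$2\det\nabla Y=2\det\nabla V+\nabla|V|^2\cdot\nabla G . \tag{4.9}$$

We integrate (4.9) over $\Omega_R$ with small discs around the zeros removed. Near $z_l$,

$$Y=-iV(z_l)\,G+\mathrm{const}+O(|\xi|^\delta).$$

So on the small circles only the last term of (4.9) contributes in the limit. On the outer circle $Y_\theta=V_\tau$, that is, $Y_k=V_k'/(ik)$ for $k\ne0$. We obtain

$$\sum_{k\ne0}\frac{|V_k'|^2}k-\sum_k(k+1)|V_k|^2=-\sum_lt_l|V(z_l)|^2 .$$

Insert (4.7). Since $m_k^2=k(k+1)$, only the mode $k=-q$ contributes on the left, and it gives $4p\operatorname{Re}c_{-q}$. With (4.8), this yields

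$$\mathcal L_{P,h}(V)=\frac{\pi m}p\sum_lt_l\,|V(z_l)|^2\ \ge0 . \tag{4.10}$$

*Step 4: strictness.* Suppose that $V(z_l)=0$ for all $l$. Then $Y$ has locally finite energy. By (4.7), the solution $Z=Y-\frac{im}qV$ is bounded at infinity, and $Z_\tau$ decays exponentially. So (4.4) gives $L_R(Z)\to0$. As $L_R(Z)$ is nondecreasing in $R$, (4.6) shows that $Z$ is constant. Thus

$$*dV-iV\,dG=\tfrac{im}q\,dV .$$

Solving this equation in the frame $(dG,d\beta)$ gives $dV=V(m\,dG-iq\,d\beta)$. Hence $V$ is a nonzero multiple of $e^{mG-iq\beta}$. But $\beta$ increases by $2\pi n_l/p$ around $z_l$, and $qn_l/p$ is not an integer when $0<n_l<p$. This contradicts the fact that $V$ is single-valued. $\square$

## 5 The general case

**Lemma 6.** *Let $P_n\to P$ and $b_n\to b$. Let $\Psi_n$ be Lagrangian maps with $\mathcal L_{P_n,b_n}(\Psi_n)\le C$. Then these values are bounded below. After adding constants, a subsequence converges weakly in $W^{1,2}_{loc}$ to a Lagrangian map $\Psi$ with*

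$$\mathcal L_{P,b}(\Psi)\le\liminf\mathcal L_{P_n,b_n}(\Psi_n).$$

**Proof of Lemma 6.** Fix a large $R$. The domains $\Omega_R$ and the exterior coordinates $w$ of the $P_n$ converge smoothly. By (4.2), the first term of (4.5) is the Dirichlet integral. Since $h_\tau$ has mean zero, the trace and Poincaré inequalities bound the last term by $C_R(1+\|\nabla\Psi_n\|_{L^2(\Omega_R)})$. This gives the lower bound, and an energy bound on every $\Omega_R$.

The first two terms of (4.5) are weakly lower semicontinuous, and the last one converges. The Lagrangian condition passes to weak limits [SW, Proposition 2.6]. $\square$

**Proof of Theorem 1(a).** Let $\mathcal C$ be the set of Lagrangian $W^{1,2}_{loc}$ maps which equal $\Phi^b$ outside a compact set. For such a map, let $\mathfrak a$ be its area minus the area of $\Phi^b$, both taken on a large disc. Put $I=\inf_{\mathcal C}\mathfrak a\in[-\infty,0]$. Choose a minimizing sequence $\tilde\Psi_n$ with $\mathfrak a(\tilde\Psi_n)\le0$.

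We apply Morrey's $\varepsilon$-conformality lemma. The Beltrami coefficient of the metric induced by $\tilde\Psi_n$ has compact support. Multiply it by a number slightly less than $1$ and solve the Beltrami equation. This gives a quasiconformal homeomorphism $F_n=z+O(1/z)$ of $\mathbb C$, holomorphic near infinity, such that $\Psi_n=\tilde\Psi_n\circ F_n$ satisfies

$$\int_{\mathbb C}\Big(\tfrac12|\nabla\Psi_n|^2-|\partial_1\Psi_n\wedge\partial_2\Psi_n|\Big)\le\frac1n. \tag{5.1}$$

Let $P_n$ be the polynomial part of $F_n^p$. By Lemma 4,

$$\mathcal L_{P_n,b}(\Psi_n)\le2\mathfrak a(\tilde\Psi_n)+\frac2n\le\frac2n. \tag{5.2}$$

*Step 1: compactness.* Suppose that $\rho_n=\rho(P_n)\to\infty$ along a subsequence. Replace $\Psi_n$, $P_n$ and $b_k$ by

$$\rho_n^{-m}\Psi_n(\rho_nz),\qquad\rho_n^{-p}P_n(\rho_nz),\qquad\rho_n^{m_k-m}b_k .$$

This multiplies $\mathcal L$ by $\rho_n^{-2m}$, and the new data tend to $0$. Lemma 6 then gives $P$ with $\rho(P)=1$ and a map with $\mathcal L_{P,0}\le0$. This contradicts Lemma 5.

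So along a subsequence $P_n\to P$. By Lemma 6 and (5.2), $I>-\infty$. After adding constants, $\Psi_n$ converges weakly to a Lagrangian map $\Phi$ with $\mathcal L_{P,b}(\Phi)<\infty$.

*Step 2: minimality.* For almost every $r$, a subsequence of the traces of $\Psi_n$ on $\partial D_r$ is bounded in $W^{1,2}$ and converges uniformly to the trace of $\Phi$. Let $\Xi$ be a Lagrangian $W^{1,2}$ map on $D_r$ with the same trace as $\Phi$. By Lemma A.1, the traces of $\Xi$ and $\Psi_n$ are joined by a Lagrangian annulus of area $o(1)$.

Replace $\Psi_n|_{D_r}$ by $\Xi$ together with this annulus. After undoing the translation and composing with $F_n^{-1}$, we obtain an element of $\mathcal C$. Since the sequence is minimizing and $I$ is finite,

$$\operatorname{Area}(\Psi_n|_{D_r})\le\operatorname{Area}(\Xi)+o(1).$$

By (5.1) and lower semicontinuity,

$$\tfrac12\int_{D_r}|\nabla\Phi|^2\le\operatorname{Area}(\Xi).$$

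The choice $\Xi=\Phi$ shows that $\Phi$ is weakly conformal. Hence $\Phi$ is a minimizing plane.

*Step 3: behaviour at infinity.* Put $\eta=\Phi-\Phi^b\circ w$. Since $L^{ext}_R(\eta)<\infty$, the modes $k=0,-1$ of $\eta$ are $O(\sqrt\tau)$, and the other modes have finite total energy. Thus

$$\int_\tau^{\tau+1}\!\!\int_0^{2\pi}|\eta|^2+|\eta_\tau|^2+|\eta_\theta|^2=O(\tau). \tag{5.3}$$

In particular, $R^{-m}\Phi(Rz)\to\Phi_{p,p+1}$ strongly in $W^{1,2}_{loc}(\mathbb C\setminus\{0\})$. By (R3) the convergence is smooth. So the singular set is finite, and $d\beta$ is asymptotic to $d\theta$. Together with Lemma 1, this shows that $g=\lambda/|\lambda|$ for a rational function $\lambda=z+O(1)$.

The map $\Phi^b\circ w$ has Lagrangian angle $\bar w/|w|$. Hence, near infinity,

$$|\operatorname{Im}\log(\lambda/w)|\le Ce^{-m\tau}(|\eta_\tau|+|\eta_\theta|).$$

The function $\log(\lambda/w)$ is holomorphic at infinity and vanishes there. By (5.3) and $m>p$, it is $O(w^{-p-1})$. Therefore $\lambda=z+O(1/z)$ and $\Phi^b\circ\lambda-\Phi^b\circ w\to0$.

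Finally, use $\lambda$ as a coordinate near infinity. The map $\Phi-\Phi^b\circ\lambda$ solves the model equation with $d=1$, and its quadratic mean on annuli is $O(\sqrt\tau)$. Its Fourier expansion therefore has no growing or linear terms, so it is bounded. Thus $\Phi$ has finite type and is asymptotic to $\Phi^b$. It is stable because it is minimizing. $\square$

## 6 The number of singular points

**Proof of Theorem 1(b).** There are countably many possible lists of types $(p_l,q_l)_{1\le l\le n}$, so we may fix one. Put $d_l=q_l-p_l$, and let $K$ be the number of indices with $d_l\neq0$. A plane asymptotic to some $\Phi^b$, with singular points $x=(x_l)$, has

$$\lambda_x=\prod_l(z-x_l)^{d_l},\qquad\sum_ld_l=1,\qquad\sum_ld_lx_l=0 .$$

So $x$ varies in a manifold of real dimension $2n-2$.

*Step 1: a Fredholm family.* For $x$ near a given $x^0$, choose diffeomorphisms $\phi_x$ of $\mathbb C$ depending smoothly on $x$, with $\phi_{x^0}=\mathrm{id}$. We require that $\phi_x$ is the translation by $x_l-x_l^0$ near $x^0_l$, and that $\lambda_x\circ\phi_x=\lambda_{x^0}$ near infinity.

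Pull back by $\phi_x$ the operator $D_1$ of Lemma 2, with the weights chosen at the end of its proof. This gives a smooth family of Fredholm operators between fixed spaces, which we write as $\mathcal F(x,\alpha)$.

For a solution $\alpha=du$, let $b_k',b_k''$ $(1\le k\le p)$ be the coefficients of $e_k,e_{-k-1}$ in the expansion of $u$ in the coordinate $\lambda$. They can be read from the Fourier coefficients of the two components of $\alpha$ on one large circle. So they extend to bounded linear functionals, independent of $x$.

Restrict $\mathcal F$ to the affine subspace on which $(b_p',b_p'')$ is that of the cone. Let $\mathcal D(x,\alpha)=b\in\mathbb C^{2p-2}$ collect the remaining coefficients. A plane $\Phi$ of the given types which is asymptotic to $\Phi^b$ gives a zero $(x,d\Phi_1)$ of $\mathcal F$ with $\mathcal D=b$.

Countably many such charts suffice. By Lemma C.1, for almost every $b$ and at every such zero,

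$$d\mathcal D:\ \mathcal T=\ker d\mathcal F\longrightarrow\mathbb C^{2p-2}\quad\text{is onto.} \tag{6.1}$$

Fix such a $b$ and assume that $\Phi$ is stable. By (3.3),

$$\text{an element of }\mathcal H\text{ which is }o(|d\Phi|)\text{ at infinity is zero.} \tag{6.2}$$

*Step 2: all singular points.* Let $(\dot x,\dot\alpha)\in\mathcal T$ with $\dot x=0$. Then $\dot\alpha\in\mathcal H$ and its leading coefficients vanish, so $\dot\alpha=0$ by (6.2). Thus $\dim_{\mathbb R}\mathcal T\le2n-2$. By (6.1), $2n-2\ge4(p-1)$, that is, $n\ge2p-1$.

*Step 3: conical points.* Let $W$ be the space of solutions of (2.2) which are

- $O(|d\Phi|)$ near the conical points,
- $o(|d\Phi|)$ at infinity,
- smooth and $O(|z-x_l|^{p_l-2})$ near each branch point $x_l$.

This is a quaternionic vector space. By Lemma B.1 the coefficient map $W\to\mathbb C^{2p-2}$ is injective, so

$$\dim_{\mathbb R}W\le4(p-1). \tag{6.3}$$

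Let $\mathcal T_0\subset\mathcal T$ be defined by $\dot x_l=0$ at all conical points. Its codimension is at most $2K-2$, and $\lambda$ does not vary along it. Undo the pull-back. An element of $\mathcal T_0$ then gives a solution

$$\alpha'=\dot\alpha-\mathrm{Lie}_{\dot\phi}\,d\Phi_1$$

of (2.2), where $\dot\phi$ is the velocity field of $\phi_x$. This field vanishes near infinity and near the conical points, and it equals $\dot x_l$ near a branch point $x_l$.

Near a branch point $g$ is smooth and $\alpha'\in L^2$, so $\alpha'$ is smooth there. In the coordinate $\zeta=z-x_l$, write

$$\Phi_1=\mathrm{const}+A_l\zeta^{p_l}+B_l\bar\zeta^{p_l}+\cdots .$$

Because of the weight imposed on $\dot\alpha$, a primitive of $\alpha'$ is

$$-p_l\big(\dot x_lA_l\,\zeta^{p_l-1}+\overline{\dot x_l}B_l\,\bar\zeta^{p_l-1}\big)+O(|\zeta|^{p_l}). \tag{6.4}$$

So the forms $\alpha'$ make up a real subspace $W_0\subset W$. They have the same coefficients at infinity as $\dot\alpha$, and (6.1) gives

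$$\dim_{\mathbb R}W_0\ge4(p-1)-(2K-2). \tag{6.5}$$

Let $\ell_l:W\to\mathbb C^2$ give the coefficients $(A,B)$ of $\zeta^{p_l-1}$ and $\bar\zeta^{p_l-1}$ in a primitive. On these coefficients the quaternions act by

$$i(A,B)=(iA,iB),\qquad j(A,B)=\bar g(x_l)\,(-i\bar B,\ i\bar A).$$

This action is linear for the complex structure $\xi\cdot(A,B)=(\xi A,\bar\xi B)$. By (6.4), $\ell_l(W_0)$ lies in a complex line $\Lambda_l$ for that structure. The quaternions preserving $\Lambda_l$ form a real 2-plane. So we can choose a quaternion $\mathfrak q\ne0$ with $\mathfrak q\Lambda_l\cap\Lambda_l=0$ at every branch point.

An element of $W_0\cap\mathfrak qW_0$ is then killed by every $\ell_l$. The lowest Taylor term of its primitive at $x_l$ is harmonic, so this term has degree at least $p_l$. The element therefore lies in $\mathcal H$, and it is zero by (6.2). Hence $2\dim_{\mathbb R} W_0\le\dim_{\mathbb R} W$. With (6.3) and (6.5), this gives $K\ge p$. $\square$

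## Appendix

### A Lagrangian annuli of small area

The following gluing argument is the usual one for compactness of minimizers; compare [SW, Section 4]. Let $\sigma=\operatorname{Im}(\bar z_1dz_1+\bar z_2dz_2)$.

**Lemma A.1.** *Let $c_n,c:S^1\to\mathbb C^2$ be bounded in $W^{1,2}$, with $c_n\to c$ uniformly and $\int_{c_n}\sigma=\int_c\sigma=0$. Then $c_n$ and $c$ are joined by Lagrangian $W^{1,2}$ annuli whose area tends to zero.*

**Proof of Lemma A.1.** We use the Gromov–Allcock inequality ([Al], [SW, Proposition 2.7]). It states that a closed $W^{1,2}$ curve of length $\ell$ with $\int\sigma=0$ is the trace of a Lagrangian $W^{1,2}$ disc of area at most $C\ell^2$.

The primitives $f_n(\theta)=\int_0^\theta c_n^*\sigma$ converge uniformly to the primitive $f$ for $c$. Fix $\delta>0$. Divide $S^1$ at points $\theta_i$ into at most $C/\delta$ arcs, on each of which $c_n$ and $c$ have length at most $\delta$.

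For large $n$, join $c_n(\theta_i)$ to $c(\theta_i)$ by a path of length at most $\delta$ along which $\int\sigma=f(\theta_i)-f_n(\theta_i)$. A segment followed by a small circle will do. Each resulting quadrilateral has $\int\sigma=0$ and length at most $4\delta$. Filling all of them gives an annulus of area at most $C\delta$. $\square$

### B A uniqueness result

**Lemma B.1.** *Let $\lambda=z+O(1)$ be rational. Let $\alpha$ solve (2.2) outside a finite set $S$ containing the zeros and poles of $\lambda$, with $\alpha=O(|z-x|^{\delta-1})$ at each $x\in S$. If the expansion of $\alpha$ at infinity has no exponentially growing mode, then $\alpha=0$.*

**Proof of Lemma B.1.** Both $\alpha$ and $j\alpha$ have zero periods. So $(\alpha,j\alpha)=d\Psi$ for a Lagrangian map $\Psi=(u,u')$.

Write $\lambda=e^{\tau+i\theta}$ near infinity. The only unbounded terms that can occur in $u$ are $\tau$ and $\tau e^{-i\theta}$. The first is excluded because the closed form $*du-iu\,dG$ has zero periods around $S$. The second is excluded because $j\,d(\tau e^{-i\theta})=d\theta-i\tau\,d\tau$ has a nonzero period. The same argument applies to $u'$. Hence $\Psi$ is bounded and $\Psi_\tau$ decays exponentially.

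Multiply the equation by $\bar\Psi$ and integrate over the disc bounded by the large curve $|\lambda|=R$. This gives

$$\int|\nabla\Psi|^2+\int dG\wedge\Psi^*\sigma=\operatorname{Re}\oint\bar\Psi\cdot\Psi_\tau .$$

Since $\Psi^*\sigma$ is closed, the second integrand is $d\big((G-\log R)\Psi^*\sigma\big)$, and its integral is zero. Letting $R\to\infty$ gives $d\Psi=0$. $\square$

### C A form of Sard's theorem

**Lemma C.1.** *Let $\mathcal F$ be a smooth Fredholm map on an open subset of a separable Hilbert space, and let $\mathcal D$ be a smooth map from that set to $\mathbb R^N$. For almost every $b$, one has $d\mathcal D(\ker d\mathcal F(y))=\mathbb R^N$ at every point $y$ with $\mathcal F(y)=0$ and $\mathcal D(y)=b$.*

**Proof of Lemma C.1.** Let $Z_r$ be the set of zeros of $\mathcal F$ at which $\dim\ker d\mathcal F=r$. For $y_0\in Z_r$, let $\pi$ be a projection onto the range of $d\mathcal F(y_0)$. Near $y_0$, the set $M=(\pi\mathcal F)^{-1}(0)$ is a smooth $r$-dimensional manifold containing $Z_r$.

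At each $y\in Z_r\cap M$, the space $T_yM$ contains $\ker d\mathcal F(y)$, and so equals it. Countably many such manifolds cover the sets $Z_r$. Apply Sard's theorem to each restriction $\mathcal D|_M$. $\square$
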